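\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\eps}{\epsilon}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[The branches of the MST are not SLEs]{The branches of the minimal spanning tree are not Schramm-Loewner evolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

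\begin{abstract}
We show that a scaling limit of a branch of the minimal spanning tree on the square or triangular lattice is locally singular with respect to $\SLE_\kappa$ for every $\kappa>0$: in no coupling does the branch contain an arc of the $\SLE$ curve. On the square lattice the boundary conditions are arbitrary. The result therefore covers watersheds, which had been predicted on numerical grounds to be $\SLE_\kappa$ curves with $\kappa\approx1.73$. The proof compares two ways in which a curve can cross a mesoscopic annulus nine times. They have the same exponent for $\SLE$, whereas a branch prefers one of them by a polynomial factor.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that the edges of a finite connected graph carry independent labels which are uniform in $[0,1]$. The \emph{minimal spanning tree} (MST) is the spanning tree with the least total label, and we call the path in it between two vertices a \emph{branch}. Among all paths with the same endpoints, the branch minimizes the largest label, then the second largest, and so on. In the plane this curve has several other names. It is the optimal path in the limit of strong disorder. By duality, it is also the \emph{watershed} between two drainage basins when the labels are read as the heights of a landscape.

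The question addressed here is whether the scaling limit of a branch is a Schramm-Loewner evolution ($\SLE$) \cite{S}. For the uniform spanning tree the answer is yes, with $\kappa=2$ \cite{LSW}. For watersheds, Daryaei, Ara\'ujo, Schrenk, Rouhani and Herrmann \cite{DASRH} ran several numerical tests and concluded that the limit is $\SLE_\kappa$ with $\kappa=1.734\pm0.005$. We will show that no value of $\kappa$ is possible, even for an arbitrarily short piece of the curve and even up to absolute continuity.

Subsequential scaling limits of the MST on $\Z^2$ were constructed by Aizenman, Burchard, Newman and Wilson \cite{ABNW}, who proved that the branches have dimension strictly between $1$ and $2$. Garban, Pete and Schramm \cite{GPS} proved that a version of the MST on the triangular lattice $\T$ has a unique scaling limit, which is invariant under similarities and has no pinch points. These results exclude very small values of $\kappa$ and, on $\T$, the values $\kappa>4$. They say nothing about the range which contains $1.73$ and $2$.

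Simulations of Wilson \cite{W} indicate that the tree is not conformally invariant, and this was put forward in \cite[Conjecture~8.1]{GPS}. Our question is of a different kind, since a failure of conformal invariance need not be visible on small scales. For example, massive loop-erased random walk has a limit which is not conformally invariant but is absolutely continuous with respect to $\SLE_2$ \cite{CW}. The closest precedents for our result are the theorem of Nolin and Werner \cite{NW} that near-critical percolation interfaces are singular with respect to $\SLE_6$, and the theorem of Miller and Qian \cite{MQ} that the geodesics of Liouville quantum gravity are singular with respect to every $\SLE_\kappa$.

We will work in the following setting, where the lattice $\mathbf L$ is $\Z^2$ or $\T$.

\begin{assumption}\label{as:main}
We are given an open set $\Omega\subseteq\C$ and finite connected graphs $G_n$, each with two marked vertices. For every compact $K\subseteq\Omega$ and all large $n$:
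\begin{enumerate}[(i)]
\item the vertices of $G_n$ in $K$, and the edges at these vertices, are those of $n^{-1}\mathbf L$;
\item the marked vertices are not in $K$.
\end{enumerate}
\end{assumption}

Nothing is assumed outside of $\Omega$, so the boundary conditions may be free, wired, periodic or mixed. The branch between two points $o,o'$ in the MST of the whole lattice is also covered. Indeed, it agrees with high probability with the branch in a sufficiently large box, and we can take $\Omega=\C\setminus\{o,o'\}$.

By a \emph{scaling limit} of the branch between the marked vertices we mean a subsequential limit in law of its trace, viewed as a random closed subset of $\Omega$ with the Fell (local Hausdorff) topology. Such limits exist by compactness. An \emph{arc} of a curve is the image of a non-degenerate time interval.

\begin{theorem}\label{thm:square}
Suppose that Assumption~\ref{as:main} holds with $\mathbf L=\Z^2$ and that $Z$ is a scaling limit of the branch. Fix $\kappa>0$ and let $\eta$ be a chordal, radial, dipolar or whole-plane $\SLE_\kappa$. In every coupling of $Z$ and $\eta$, almost surely no arc of $\eta$ is contained in $Z$.
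\end{theorem}

In particular, if the branches converge to a curve which enters $\Omega$, then the law of that curve is singular with respect to that of $\eta$. With $\kappa=2$, the theorem says that branches of the minimal and uniform spanning trees cannot be coupled so as to share a piece in the limit. We note that our landscape has its heights on edges, while simulations often put them on sites.

On $\T$ we follow \cite{GPS}. The vertices carry independent uniform labels $V(v)$, and the edges $\{u,v\}$ are ordered lexicographically according to $(V(u)\vee V(v),V(u)\wedge V(v))$.

\begin{theorem}\label{thm:tri}
Suppose that $o,o'\in\C$ are distinct and that $Z\subseteq\C\setminus\{o,o'\}$ is the scaling limit of the branch between $o$ and $o'$ in the MST of $n^{-1}\T$. Then the conclusion of Theorem~\ref{thm:square} holds.
\end{theorem}

Our starting point is the method of \cite{MQ}. An optimal path admits no shortcuts. Moreover, outside an event whose probability is an arbitrarily large power of the scale, almost all of the concentric annuli around a point are good for building shortcuts. In \cite{MQ} it follows that a geodesic never crosses a mesoscopic annulus many times, whereas $\SLE$ does.

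That conclusion is not available for the MST, since closed arms of percolation can keep many crossings apart at a polynomial cost. We will use the good annuli to compare two ways of joining up the crossings. A link between two neighboring crossings is forbidden only if its labels are lower than the highest label on the part of the branch which it skips. If the crossings are joined at the outer end of the annulus, this forbids essentially all critical links. If they are joined at the inner end, a critical link is allowed at most scales, and the freedom to include or omit these links changes the exponent. For $\SLE$ there is no such difference between the two ends, because of inversion symmetry.

Two further ideas are borrowed. The description of the MST through the pivotal sites whose labels lie in the near-critical window is due to Camia, Fontes and Newman \cite{CFN} and to \cite{GPSnc,GPS}. Gaining an exponential factor by counting local modifications goes back to Kesten's pattern theorem \cite{K63}; see \cite{BN} for a counting argument which separates two arm exponents.

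\subsection*{Outline}
Section~\ref{sec:prelim} collects the facts that we need about optimal paths, percolation and $\SLE$. It also defines the two crossing patterns and states the two estimates on their frequencies (Propositions~\ref{prop:mst} and~\ref{prop:sle}). In Section~\ref{sec:simple} we show that the limit of a branch is locally a simple curve. In Section~\ref{sec:sing} we prove the estimate for the MST and deduce the theorems. The estimate for $\SLE$ is proved in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Optimal paths}

In order to treat both lattices at once, we put all labels on vertices. For $\mathbf L=\Z^2$ we subdivide each edge of $G_n$, give its label to the new vertex, and give the label $0$ to the old vertices. The vertices with a random label are called \emph{sites}, and their labels $V(v)$ are always taken to be distinct. A set is \emph{$p$-open} if all of its labels are at most $p$.

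A \emph{bypass} of a simple path $P$ is a path which meets $P$ exactly at its two endpoints. It \emph{skips} the vertices of $P$ strictly between these endpoints. Its \emph{height} is the largest label in its interior (zero if there is none). Let $m(v)$ be the least height of a bypass which skips $v$, with $m(v)=1$ if there is no such bypass. We call $P$ \emph{optimal} if $V(v)<m(v)$ for each interior site $v$ of $P$. Equivalently, for each such $v$,
\begin{equation}\label{eq:opt}
\begin{gathered}
\text{every path which avoids $v$ and joins the two parts of $P\setminus\{v\}$}\\
\text{contains a site $q\notin P$ with $V(q)>V(v)$.}
\end{gathered}
\end{equation}

There is exactly one optimal path between two given vertices. For existence, minimize the sum of $2^{\mathrm{rank}(v)}$ over the sites of the path. For uniqueness, apply~\eqref{eq:opt} to the highest site in the symmetric difference of two candidates.

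We write $P$ for the optimal path between the marked vertices of $G_n$. For $\mathbf L=\Z^2$ it is the branch. For $\mathbf L=\T$ it may differ from the branch, and the two are compared in Lemma~\ref{lem:tri}. The following three properties are immediate from the definition.
\begin{enumerate}
\item[(O1)] Raising labels off $P$ does not change $P$.
\item[(O2)] If a $p$-open circuit bounds a part of the lattice which contains no marked vertex, then $P$ is $p$-open inside it.
\item[(O3)] Given $P$ and the labels off $P$, the labels of the interior sites $v$ of $P$ are independent and uniform in $[0,m(v)]$.
\end{enumerate}

\subsection{Near-critical percolation}

In this subsection distances are in lattice units. For $k=4,5,6$, let $A_k(z;r,R;h)$ be the event that $B(z,R)\setminus B(z,r)$ has $k$ disjoint crossings whose types, in cyclic order, are respectively $ococ$, $oococ$ and $oocooc$. A crossing of type $o$ has labels at most $1/2+h$. A crossing of type $c$ has labels at least $1/2-h$, and on $\Z^2$ it is a dual path. When $z$ is a site and $r=1$, the arms start next to $z$ and do not use its label. Put
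\[
\alpha(r,R)=\p[A_4(0;r,R;0)],\qquad w(r)=\frac1{r^2\alpha(1,r)}.
\]
The following facts hold on both lattices.

\begin{enumerate}
\item[(P1)] \cite{K87,N} We have $\alpha(r_1,r_2)\alpha(r_2,r_3)\asymp\alpha(r_1,r_3)$. For some $\beta>0$ we have $\alpha(r,R)\ge c(r/R)^{2-\beta}$, so that $w(R)\le C(r/R)^\beta w(r)$ for $r\le R$. When $h=0$, the events $A_5$ and $A_6$ have probabilities at most $C(r/R)^2$ and $C(r/R)^{2+\beta}$.
\item[(P2)] \cite[Proposition~1.3]{GPS} If $h\le Kw(R)$, then
\[
\p[A_k(z;r,R;h)]\le C(K)\,\p[A_k(z;r,R;0)].
\]
The case $k=4$ is from \cite{DSV,GPSnc}.
\item[(P3)] Fix $\theta>0$. For $K\ge1$ and $r$ large, outside an event of probability $Ce^{-c\sqrt K}$, no path of diameter $\theta r$ in $B(z,r)$ is $(1/2-Kw(r))$-open, and no such (dual) path has all labels above $1/2+Kw(r)$. The constants depend only on $\theta$.
\end{enumerate}
Property (P3) is exponential decay beyond the correlation length. That length is $O(rK^{-1/2})$ by Kesten's scaling relation and the monotonicity of $\alpha$; see \cite{K87,N}.

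We will produce arms by planar duality. Suppose that $\omega$ is a $(1/2+h)$-open subset of $B(v,r)$ which contains all vertices of this ball with label less than $1/2-h$. If two distinct components of $\omega\setminus\{v\}$ join neighbors of $v$ to $\partial B(v,r)$, then $A_4(v;1,r;h)$ occurs. Adding $P$ to the vertices with label less than $1/2-h$, we obtain that
\begin{equation}\label{eq:piv}
\begin{gathered}
\text{if $v\in P$, $m(v)\ge1/2-h$, and $P$ is $(1/2+h)$-open in $B(v,r)$,}\\
\text{then $A_4(v;1,r;h)$ occurs.}
\end{gathered}
\end{equation}

The next bound is of a standard type; compare \cite{Ki}.

\begin{lemma}\label{lem:moments}
Suppose that $S$ has diameter at most $Kr$ and that $h\le Kw(r)$. Let $Y$ be the number of sites $v\in S$ for which $A_4(v;1,r;h)$ occurs. Then $\E[(w(r)Y)^k]\le C(K,k)$ for every $k\ge1$.
\end{lemma}

\begin{proof}
Order a $k$-tuple of sites so that each $v_l$ is, among the remaining sites, farthest from $\{v_1,\dots,v_{l-1}\}$. Let $d_l$ be this distance truncated to $[1,r]$, with $d_1=r$ and $d_{k+1}=1$. The non-empty annuli among $B(v_i,d_l/4)\setminus B(v_i,2d_{l+1})$, $i\le l\le k$, are pairwise disjoint. By (P1) and (P2), the probability that all $k$ sites are counted is at most
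\[
C\prod_l\alpha(d_{l+1},d_l)^l\le C\prod_l\alpha(1,d_l).
\]
Now sum over $v_k,\dots,v_1$ in turn. By (P1), each sum is at most $Cr^2\alpha(1,r)$.
\end{proof}

\subsection{The Schramm-Loewner evolution}\label{ss:sle}

Recall that $\SLE_\kappa$ is simple for $\kappa\le4$. For $\kappa>4$, each of its arcs either separates the plane or has interior points \cite{RS}. The different types of $\SLE_\kappa$ are locally absolutely continuous with respect to each other \cite{SW}.

Fix $\kappa\in(0,4]$, put $d=1+\kappa/8$, and let $\eta$ be a chordal $\SLE_\kappa$ in a simply connected domain $D$. It is reversible \cite{Z08}. Let $\CM$ be its $d$-dimensional Minkowski content measure, which is conformally covariant \cite{LR}. Let $\p^w$ be the law of two-sided radial $\SLE_\kappa$ through $w$, that is, of $\eta$ conditioned to hit $w$. The facts below are used only in the appendix. In (S2) and (S4), points and arcs are confined to a fixed compact subset of $D$.

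\begin{enumerate}
\item[(S1)] \cite{Z19a} We have $\p(d\eta)\CM(dw)=G(w)\,dw\,\p^w(d\eta)$, where the Green's function $G$ is positive and continuous.
\item[(S2)] \cite{RZ,Z19b} We have $\E[\CM(B(z,r))^k]\le C_kr^{kd}$ for all $k$. Almost surely, uniformly as $r\to0$, every ball of radius $r$ has content at most $r^{d-o(1)}$ and every arc of diameter $r$ has content at least $r^{d+o(1)}$. The last statement is the H\"older continuity of the natural parameterization.
\item[(S3)] \cite{LR} The law $\p^w$ is conformally invariant and has the domain Markov property up to the time at which $w$ is hit. Let $\Theta/\pi$ be the harmonic measure from $w$ of the left side of the boundary. Once the conformal radius has decreased by a large fixed factor, the density of $\Theta$ is comparable to the stationary density $c\sin^{8/\kappa}$, uniformly in the starting value.
\item[(S4)] \cite{FL} Under $\p^w$, the probability that the curve leaves $B(w,\rho)$ between first reaching $\overline{B(w,r)}$ and hitting $w$ is at most $C(r/\rho)^u$, where $u=u(\kappa)>0$.
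\item[(S5)] \cite{KS} Let $A$ be an annulus with radii $r<R$ whose inner circle meets $\partial D$. The probability that $\eta$ crosses $A$ within a component of $A\cap D$ which does not separate its two endpoints is at most $C(r/R)^u$, uniformly in $D$.
\item[(S6)] \cite[Lemma~2.3]{MW} Given a simple path in $\h$ from $0$ and $\eps>0$, an $\SLE_\kappa$ in $\h$ has positive probability to come within $\eps$ of the end of the path before leaving its $\eps$-neighborhood.
\end{enumerate}

A \emph{two-sided whole-plane} $\SLE_\kappa$ \cite{Z21} is a whole-plane $\SLE_\kappa(2)$ from $\infty$ to $0$, followed by a chordal $\SLE_\kappa$ from $0$ to $\infty$ in the complement. Its law is invariant under scalings and rotations. If it is stopped when the conformal radius from $0$ reaches a given value, then $\Theta$ has the stationary law and the remainder is a two-sided radial $\SLE_\kappa$. Both of its arms are reversible \cite{MS,Z08}, so the law of its trace is invariant under $\zeta\mapsto-1/\zeta$.

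\subsection{Two meanders}\label{ss:meander}

Given a center $z\in\C$ and an angle $\phi$, we use the coordinates
\[
x=\log|\zeta-z|,\qquad y=\arg(\zeta-z)-\phi .
\]
The terms \emph{log-distance} and \emph{log-diameter} refer to the supremum norm in these coordinates. For $0\le i\le8$, \emph{lane $i$} is the line $y=y_i:=\pi/2+(i-4)/10$. We consider the two orders
\[
\sigma=(0,5,4,3,6,7,2,1,8),\qquad \sigma^*=(0,7,6,1,2,5,4,3,8).
\]

For $\tau\in\{\sigma,\sigma^*\}$ and $s<t$, we define a simple polygonal path $\Gamma(\tau,s,t)$ from $(s-1,y_0)$ to $(t+1,y_8)$. It runs along the lanes in the order $\tau$, alternately outward and inward. It passes from lane $i$ to the next lane $i'$ along a segment on which $x$ is constant. This segment is an \emph{outer turn} at $x=t+|i-i'|/10$ or an \emph{inner turn} at $x=s-|i-i'|/10$. The turns join the following pairs of lanes.
\[
\begin{array}{c|c|c}
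 &\text{inner turns}&\text{outer turns}\\ \hline
\sigma&\{4,5\},\{3,6\},\{2,7\},\{1,8\}&\{0,5\},\{1,2\},\{3,4\},\{6,7\}\\
\sigma^*&\{4,5\},\{1,2\},\{6,7\},\{3,8\}&\{0,7\},\{1,6\},\{2,5\},\{3,4\}
\end{array}
\]

Two features of these orders will matter. First, when $z=0$ and $\phi=0$, the map $\zeta\mapsto-1/\zeta$ takes $\Gamma(\sigma,s,t)$ to the reversal of $\Gamma(\sigma^*,-t,-s)$. Second, the only inner turn of $\sigma$ between neighboring lanes is $\{4,5\}$, while $\sigma^*$ has this turn and also $\{1,2\}$.

For $\delta\le1/100$, let $E_{z,\phi}(\tau,s,t,\delta)$ be the set of curves with the following property. Some arc of the curve, run in one of its two directions, is at uniform log-distance less than $\delta$ from $\Gamma(\tau,s,t)$ modulo reparameterization, and the rest of the curve avoids
\[
\{s-1+\delta\le x\le t+1-\delta,\ \ \delta\le y\le\pi-\delta\}.
\]
This set of curves is open, and its closure is contained in $E_{z,\phi}(\tau,s,t,\delta')$ for every $\delta'>\delta$.

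We now count the places at which a curve makes each meander. Given $\lambda\ge1$ and a large integer $L$, put
\begin{equation}\label{eq:scales}
t=-\lambda L,\qquad s=t-10L,\qquad \ell=e^s/L .
\end{equation}
Let $I=(1/200,1/100)$ and $\eps\in(0,1/100)$. A \emph{truncation} is a pair $(s',t')=(s+10k,t-10k')$ with integers $1\le k,k'\le2\eps L$. For a curve $\gamma$, a disk $U$ and $\delta\in I$, consider the points $z\in U\cap\ell\Z^2$ with $\dist(z,\gamma)<200\delta\ell$. Among these points,
\begin{itemize}
\item $N_L(\gamma,U,\delta)$ counts those with $\gamma\in E_{z,\phi}(\sigma,s,t,\delta)$ for some $\phi$;
\item $N_L^*(\gamma,U,\delta,\eps)$ counts those with $\gamma\in E_{z,\phi}(\sigma^*,s',t',\delta)$ for some $\phi$ and some truncation.
\end{itemize}

\begin{proposition}\label{prop:mst}
For each $\lambda\ge1$ there exists $b>0$ with the following property. Fix $\delta<\delta'$ in $I$, $\eps\in(0,1/100)$ and a disk $U$ with $\overline U\subseteq\Omega$. For all large $L$ and all $M\ge e^{21L}$,
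\[
\limsup_{n\to\infty}\p\big[N_L(P,U,\delta)\ge e^{-bL}M,\ \ N_L^*(P,U,\delta',\eps)\le M\big]\le e^{-bL}.
\]
\end{proposition}

\begin{proposition}\label{prop:sle}
For each $\kappa\in(0,4]$ there exist $\lambda\ge21$ and a non-increasing function $g\colon I\to[0,\lambda-21]$ with the following property. For $\delta\in I$ there is an infinite set of integers $\CL(\delta)$ such that, for all $\delta'\in I$ with $\delta'>\delta$ and all $\eps\in(0,1/100)$, a chordal $\SLE_\kappa$ curve $\eta$ in any domain $D$ almost surely satisfies
\begin{align}
N_L(\eta,U,\delta')&\ge\ell^{-d}e^{-(g(\delta)+\eps)L}&&\text{for all large }L\in\CL(\delta),\label{eq:lower}\\
N_L^*(\eta,U,\delta,\eps)&\le\ell^{-d}e^{-((1-4\eps)g(\delta')-\eps)L}&&\text{for all large }L,\label{eq:upper}
\end{align}
for every rational disk $U$ which meets $\eta$ and has $\overline U\subseteq D$.
\end{proposition}

It is essential that $b$ does not depend on $\delta$, $\delta'$ or $\eps$.

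\section{Simplicity of the limit}\label{sec:simple}

From now on the lattice has mesh $1/n$. Let $K\subseteq\Omega$ be compact and let $\eps>0$ be small. By (P3) and (O2), we can take $h$ to be a large constant times $w(n)$ so that the following has probability as close to $1$ as we like:
\begin{equation}\label{eq:regular}
\begin{gathered}
\text{within distance $2\eps$ of $K$, the path $P$ is $(1/2+h)$-open}\\
\text{and every $(1/2-h)$-open path has diameter less than $\eps/10$.}
\end{gathered}
\end{equation}
Our first lemma is the absence of pinch points, proved as in \cite{GPS} with six arms.

\begin{lemma}\label{lem:pinch}
The probability that there exist $u,u'\in P\cap K$ with $|u-u'|<\theta$, such that $P$ leaves $B(u,\eps)$ between $u$ and $u'$, tends to $0$ as $n\to\infty$ and then $\theta\to0$.
\end{lemma}

\begin{proof}
Assume~\eqref{eq:regular}. Between $u$ and $u'$ there is a site $v$ of $P$ outside of $B(u,\eps/2)$ with $V(v)>1/2-h$. The path $P$ crosses $B(u,\eps/2)\setminus B(u,\theta)$ twice before $v$ and twice after $v$. By~\eqref{eq:opt}, the two pairs of crossings lie in different components of $(P\cup\{V<1/2-h\})\setminus\{v\}$. They are therefore separated by two crossings of type $c$. By (P1), (P2) and a union bound over $O(\theta^{-2})$ balls, this has probability $O(\theta^\beta)$.
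\end{proof}

For a rational disk $B$ with $\overline B\subseteq\Omega$, let $P^B$ be the part of $P$ between its first and last visits to $B$. We replace it by an isolated cemetery state if there is no visit, or if this part goes farther than $\frac12\min(1,\dist(B,\partial\Omega))$ from $B$.

Lemma~\ref{lem:pinch} shows that, with high probability, the endpoints of successive steps of size $\eps$ along $P^B$ are $\theta$-separated. Their number is therefore tight. Hence $P^B$ is tight as a curve modulo reparameterization, and by the same lemma its limits are simple. Given a scaling limit $Z$ of $P$, we pass to a further subsequence along which all of the $P^B$ converge, jointly with $Z$, to limits $\gamma^B$. Applying Lemma~\ref{lem:pinch} once more, we see that almost surely
\begin{equation}\label{eq:local}
\begin{gathered}
\text{each point of $Z$ lies in a disk $B$ such that}\\
\text{$\gamma^B$ is a simple curve and $Z\cap B=\gamma^B\cap B$.}
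\end{gathered}
\end{equation}

\begin{lemma}\label{lem:tri}
In the setting of Theorem~\ref{thm:tri}, let $\widetilde P$ be the branch and let $P$ be the optimal path in a sufficiently large box. For each $\eps>0$, the probability that $\widetilde P$ lies in the $\eps$-neighborhood of $P$ tends to $1$.
\end{lemma}

\begin{proof}
Both paths are \emph{minimax}: each subpath minimizes the largest label among the paths with the same endpoints.

By the Russo-Seymour-Welsh estimates, the following holds with high probability when $\theta$ is small. In $B(o,\eps/2)\setminus B(o,\theta)$ there are two $1/2$-open circuits around $o$, separated by a circuit with labels above $1/2$. Consider the highest site of a minimax path between its first visits to the two open circuits. Its label is the least possible maximum over all paths between these circuits. This site is therefore the same for $P$ and $\widetilde P$, and neither path returns to the inner circuit after visiting it. The same holds at $o'$. A large open circuit, surrounded by one with labels above $1/2$, confines both paths.

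It thus suffices to consider the bypasses $Q\subseteq\widetilde P$ of $P$ which lie in a fixed compact set $K\subseteq\C\setminus\{o,o'\}$. Suppose that such a $Q$ has diameter at least $\eps$, and assume~\eqref{eq:regular}. The labels skipped by $Q$ are less than its height. Since $\widetilde P$ is minimax, the highest site of $Q$ must then be an endpoint $u$. Hence $|V(u)-1/2|\le h$.

By~\eqref{eq:opt} and duality, the two arms of $P$ from $u$ are separated by two arms off $P$ with labels above $V(u)$. The interior of $Q$ gives a fifth arm which is disjoint from these four. By (P1) and (P2), the expected number of such sites $u$ is $O(n^2\cdot h\cdot n^{-2})$, which tends to $0$.
\end{proof}

\section{Singularity}\label{sec:sing}

The proof of Proposition~\ref{prop:mst} has three steps. Suppose that $P$ makes the meander $\sigma$.
\begin{itemize}
\item At the cost of a factor $2$, its labels are well below $1/2$ away from the outer end of the meander (Lemma~\ref{lem:labels}).
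\item At a polynomial cost in $L$, we can then change the turns from those of $\sigma$ to those of $\sigma^*$ (Lemma~\ref{lem:rewire}).
\item The configurations obtained in this way are exponentially rare among those with the meander $\sigma^*$, since they have no low links between lanes $1$ and $2$ (Lemma~\ref{lem:rungs}).
\end{itemize}

Until Section~\ref{ss:count} we fix $z\in U$ and $\phi$, and all bounds are uniform in them. The scales $s,t$ are given by~\eqref{eq:scales}. Each statement is for $L$ large and then $n$ large depending on $L$. We write $w_j=w(ne^j)$, so that
\begin{equation}\label{eq:w}
w_j\le Ce^{-\beta(j-i)}w_i\quad\text{for } i\le j,
\end{equation}
and we put
\[
R_j=\{|x-j|\le2,\ |y-\pi/2|\le1\},\qquad R_j^+=\{|x-j|\le3,\ |y-\pi/2|\le3/2\}.
\]
The \emph{grid scales} are $s+10k$ for $1\le k<L$. A site $v$ is \emph{$h$-pivotal} if it has the four arms of $A_4(\,\cdot\,;h)$ up to Euclidean distance $|v-z|/100$.

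\subsection{Good scales}

Fix $K,N\ge1$ and $\rho\le1/1000$. The \emph{window} at scale $j$ is the interval $[1/2-2Kw_j,1/2+2Kw_j]$. A vertex of $R_j$ is \emph{low} if its label is below the window, and it is a \emph{window site} if its label is in the window. Let $\Pi_j$ be the set of window sites of $R_j$ which are $2Kw_j$-pivotal. We say that $j$ is \emph{good} if:
\begin{enumerate}
\item[(G1)] every $(1/2-Kw_j)$-open path in $R_j^+$ has log-diameter less than $\rho$;
\item[(G2)] every coordinate rectangle in $R_j^+$ with sides at least $\rho$ is crossed in both directions by $(1/2+Kw_j)$-open paths;
\item[(G3)] $|\Pi_j|\le N$.
\end{enumerate}
The following is our version of \cite[Proposition~4.3]{MQ}.

\begin{lemma}\label{lem:good}
For all $a,\theta,\rho>0$ there exist $K,N$ such that, outside an event of probability $e^{-aL}$, fewer than $\theta L$ grid scales fail to be good.
\end{lemma}

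\begin{proof}
By (P3), conditions (G1) and (G2) have probability close to $1$ when $K$ is large. Whether a site is pivotal is independent of its own label, so Lemma~\ref{lem:moments} gives $\E|\Pi_j|\le C(K)$. Hence (G3) has probability close to $1$ when $N$ is large. The sets $R_j^+$ are disjoint, so the grid scales are independent. If each fails with probability at most $q$, then the probability in question is at most $2^Lq^{\theta L}$.
\end{proof}

An \emph{operation} at a set $J$ of grid scales selects some window sites in the sets $R_j$, $j\in J$. It assigns to each selected site a subinterval of its window, of relative length at least $\theta$. A \emph{full outcome} is a labeling obtained by moving the labels of all selected sites into their intervals. The corresponding \emph{reduced outcome} makes these changes only on $\bigcup_j\Pi_j$.

\begin{lemma}\label{lem:surgery}
\begin{enumerate}[(i)]
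\item Suppose that all $j\in J$ are good. Then a full outcome and its reduced outcome have the same optimal path, and the same labels along it.
\item Let $A,A'$ be events. Suppose that for each labeling in $A$ all $j\in J$ are good, and that there is an operation at $J$ all of whose reduced outcomes lie in $A'$. Then $\p[A']\ge(\theta/2)^{N|J|}\p[A]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Moving labels within their windows does not change $\Pi_j$. By (G2), there is a $(1/2+Kw_j)$-open circuit in $R_j^+$ around the $1/10$-neighborhood of $R_j$, and such moves do not affect it either. By (O2) and~\eqref{eq:piv}, after any such moves every window site of $R_j$ on the optimal path belongs to $\Pi_j$.

Now change the label of one window site outside of $\Pi_j$. This site is off the optimal path both before and after the change, so by (O1) the path is the same. Repeating this proves (i).

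For (ii), choose each site of $\bigcup_j\Pi_j$ independently with probability $1/2$, and resample the labels of the chosen sites uniformly in their windows. This preserves the law of the labels. Starting from a labeling in $A$, it produces a reduced outcome with probability at least $(\theta/2)^{N|J|}$.
\end{proof}

\subsection{Annulus estimates}

Fix $a\ge1$, $\delta<\delta'$ in $I$ and $\eps\in(0,1/100)$. From now on
\[
h=L^3w_t,\qquad \CI=(s+\Z)\cap[s,t-10\eps L].
\]
By~\eqref{eq:w}, we have $h/w_i\le CL^3e^{-10\beta\eps L}$ for $i\in\CI$.

Let $c_0\in(0,1)$ be small enough that $c_0w_j\le w_i/2$ whenever $i\le j$. Call $j\in\CI$ \emph{clear} if all sites of $P$ in the sets $R_i$ with $i\in\CI$, $i\le j$, have label less than $1/2-c_0w_j$. Let $H$ be the event that:
\begin{enumerate}
\item[(H1)] $P$ is $(1/2+h)$-open in $B(z,e^{t+2})$;
\item[(H2)] every $(1/2-h)$-open path in $R_t$ has log-diameter less than $1/20$;
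\item[(H3)] the sites of $P$ in $\bigcup_{i\in\CI}R_i$ have labels less than $1/2-h$;
\item[(H4)] all but at most $L/5$ of the grid scales in $\CI$ are clear.
\end{enumerate}

\begin{lemma}\label{lem:labels}
We can choose $c_0$, depending only on $a$, so that for every set $\mathcal E$ of paths,
\[
\p[P\in\mathcal E]\le2\,\p[\{P\in\mathcal E\}\cap H]+Ce^{-aL}.
\]
\end{lemma}

\begin{proof}
By (P3) and (O2), conditions (H1) and (H2) fail with probability at most $Ce^{-cL^{3/2}}$.

Let $Y_i$ be the number of $w_i$-pivotal sites in $R_i$. We claim that there is a constant $A=A(a)$ such that, outside an event of probability $Ce^{-aL}$,
\begin{equation}\label{eq:Y}
\begin{gathered}
w_iY_i\le e^{\beta\eps L}\quad\text{for all }i\in\CI,\\
w_j\sum_{i\in\CI,\,i\le j}Y_i\le A\quad\text{for all but $L/100$ of the }j\in\CI .
\end{gathered}
\end{equation}
The first bound follows from Lemma~\ref{lem:moments} with a high moment. For the second, let $\xi_i$ be the number of integers $k\ge0$ with $w_iY_i>A_0e^{\beta k/2}$. By Lemma~\ref{lem:moments}, for any $\mu>0$ we can choose $A_0$ so that $\E[e^{\mu\xi_i}]\le2$. The $\xi_i$ in one residue class modulo $10$ are independent. Their sum therefore exceeds $L/1000$ with probability at most $2^{L+1}e^{-\mu L/1000}$, which is at most $e^{-aL}$ for large $\mu$. For all but $\sum_i\xi_i$ values of $j$, we have $w_iY_i\le A_0e^{\beta(j-i)/2}$ for every $i\le j$. Together with~\eqref{eq:w}, this proves the claim.

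Let $Y_i'$ be the number of sites $v\in P\cap R_i$ with $m(v)\ge1/2-w_i$. It is determined by $P$ and the labels off $P$. On (H1) we have $Y_i'\le Y_i$, by~\eqref{eq:piv}.

Now condition on $P$, on the labels off $P$ and on (H1), and suppose that~\eqref{eq:Y} holds for the $Y_i'$. By (O3), the labels of $P$ in $B(z,e^{t+2})$ are independent and uniform in $[0,m(v)\wedge(1/2+h)]$. Let $h\le u\le w_i$. Only a site counted by $Y_i'$ can have label at least $1/2-u$, and each does so with probability at most $6u$.

Taking $u=h$, we see that (H3) fails with conditional probability at most $6h\sum_iY_i'=o(1)$. Taking $u=c_0w_j$, we see that a scale $j$ which satisfies the second bound in~\eqref{eq:Y} fails to be clear with conditional probability at most $6c_0A$. Choose $c_0$ so that $6c_0A\le1/100$. By Markov's inequality, (H4) then fails with conditional probability at most $1/10$. Thus (H3) and (H4) hold together with conditional probability at least $1/2$, and the lemma follows.
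\end{proof}

Let $\CA$ be any set of paths which is stable under replacing a subpath in $\{s-2<x<t+2\}$ by another one in the same annulus. Suppose that $P\in E_{z,\phi}(\sigma^*,s',t',\delta')$ and that $j\in(s',t')$ is a grid scale. A \emph{rung} at scale $j$ is a bypass of $P$ in $R_j^+$, of height at most $1/2-h$, from the part of $P$ near lane $1$ to the part near lane $2$. Let $F(s',t')$ be the event that:
\begin{enumerate}
\item[(F1)] $P\in\CA\cap E_{z,\phi}(\sigma^*,s',t',\delta')$;
\item[(F2)] there is no rung at any grid scale in $(s',t')$;
\item[(F3)] for at least $3L/4$ grid scales $j\in(s',t')$, all labels of $P$ in
\[
S_j=\{s'-1/2\le x\le j+2,\ \ y_1-1/20\le y\le y_2+1/20\}
\]
are less than $1/2-c_0w_j$.
\end{enumerate}

\begin{lemma}\label{lem:rewire}
There is a constant $C$, which does not depend on $L$ or $\CA$, such that
\[
\p[\{P\in\CA\cap E_{z,\phi}(\sigma,s,t,\delta)\}\cap H]\le C\sum\p[F(s',t')]+e^{-aL}.
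\]
The sum is over the truncations with $t'\in\CI$.
\end{lemma}

\begin{proof}
Take $\rho$ much smaller than $\delta'-\delta$ and apply Lemma~\ref{lem:good} with $\theta=\eps/2$. Outside an event of probability $e^{-aL}$, there is a truncation with $t'\in\CI$ for which both $s'$ and $t'$ are good. Fix such a truncation and a labeling $V$ in the event on the left. By Lemma~\ref{lem:surgery}(ii), it suffices to find an operation at $\{s',t'\}$ whose reduced outcomes lie in $F(s',t')$.

We orient $P$ like $\Gamma(\sigma,s,t)$, and we call the part of $P$ which is matched with lane $i$ \emph{strand $i$}.

\smallskip
\emph{Step 1. Old pieces.} By (G1), each of the strands $1,\dots,8$ has a site with $|x-s'-1|\le1/10$ and label above $1/2-Kw_{s'}$. Similarly, each of the strands $0,\dots,7$ has a site with $|x-t'+1|\le1/10$ and label above $1/2-Kw_{t'}$. Choose one site of each kind and call these sites \emph{anchors}.

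For $1\le i\le7$, let $O_i$ be the part of strand $i$ between its anchors. Let $O_0$ be all of $P$ up to the anchor of strand $0$, and let $O_8$ be all of $P$ from the anchor of strand $8$ onward. These are the \emph{old pieces}, and they include the anchors. We have that
\begin{equation}\label{eq:hard}
\begin{gathered}
\text{if $i\ne i'$ and $\{i,i'\}$ is not an inner turn of $\sigma$, then every path}\\
\text{from $O_i$ to $O_{i'}$ has an interior site with $V>1/2-h$.}
\end{gathered}
\end{equation}
Indeed, $P$ makes an outer turn between $O_i$ and $O_{i'}$, and by (H2) this turn contains a site with label above $1/2-h$. Either the path visits that site, or~\eqref{eq:opt} applies to it.

\smallskip
\emph{Step 2. New pieces.} Consider a turn $\{i,i'\}$ of $\Gamma(\sigma^*,s',t')$. It lies in $R_j$, where $j$ is $s'$ or $t'$. By (G2), there is a $(1/2+Kw_j)$-open path within uniform log-distance $O(\rho)$ of this turn extended by $1/50$ at both ends. This path meets strands $i$ and $i'$.

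Form a walk as follows. Start at the anchor of $O_i$ in $R_j$ and follow strand $i$ away from $O_i$ until it meets this path. Follow the path to the corresponding point of strand $i'$, and then follow that strand to its anchor. The walk is $(1/2+Kw_j)$-open by (H1).

List the vertices of the walk which are not low, in order. Begin with the first of them, which is an anchor. Repeatedly jump to the last vertex in the list which can be reached from the current one by a path with low interior. We call the vertices visited \emph{knots}. Join each knot to the next by the path which is optimal among those with low interior, and call that path a \emph{link}. The links form the \emph{new piece} for this turn. By construction,
\begin{equation}\label{eq:link}
\begin{gathered}
\text{if a path with low interior joins two vertices of a new piece,}\\
\text{then these vertices lie on a common link.}
\end{gathered}
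\end{equation}
In particular, the new piece is simple.

Let $v$ be the anchor of $O_i$ on the new piece. No path with low interior joins $O_i\setminus\{v\}$ to a knot other than $v$. Indeed, such a path is short by (G1), so that knot would lie on strand $i$ beyond $v$. This would contradict~\eqref{eq:opt} at $v$, because $v$ is not low. Each interior vertex of a link is joined through low vertices to a knot other than $v$. Consequently
\begin{equation}\label{eq:anchor}
\begin{gathered}
\text{$O_i\setminus\{v\}$ is disjoint from the new piece, and no path with low}\\
\text{interior joins it to a vertex of the new piece other than $v$.}
\end{gathered}
\end{equation}

The old and new pieces thus form a simple path $P'$. The knots occur in the order of the walk, and each link has log-diameter $O(\rho)$. Hence $P'\in E_{z,\phi}(\sigma^*,s',t',\delta')$. Also $P'\in\CA$. Each new piece is $(1/2+Kw_j)$-open and is at log-distance at least $1/2$ from $\partial R_j$.

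\smallskip
\emph{Step 3. The operation.} For $j=s',t'$, we select two kinds of window sites in $R_j$.
\begin{itemize}
\item An interior site of a new piece with label above $1/2-Kw_j$ is assigned the bottom quarter of the window.
\item A site off $P'$ with label below $1/2+Kw_j$ is assigned the top quarter.
\end{itemize}
Let $V'$ be a full outcome. Then $V'\le V$ on $P'$ and $V'\ge V$ off $P'$. Each vertex of $R_j\setminus P'$ is either low or a \emph{wall}, by which we mean that $V'\ge1/2+Kw_j$. By (H3),
\begin{equation}\label{eq:below}
V'<1/2-h\quad\text{on }P'\setminus(O_0\cup O_8).
\end{equation}

We claim that $P'$ is optimal for $V'$. Let $Q$ be a bypass of $P'$ which skips a site $v$. We must show that its $V'$-height exceeds $V'(v)$.

\emph{Case 1: an endpoint of $Q$ is interior to a new piece in $R_j$.} Suppose first that $Q$ contains no wall of $R_j$. By (G1), its interior is then low and short. By~\eqref{eq:anchor} and~\eqref{eq:link}, it is a bypass of a single link, and links are optimal.

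Suppose next that $Q$ contains a wall of $R_j$. We are done unless $V'(v)\ge1/2+Kw_j$. In that case, by~\eqref{eq:below} and (H1), $v$ lies on $O_0$ or $O_8$ and outside of $B(z,e^{t+2})$. Prolong $Q$ along the new piece to an anchor. The resulting path avoids $v$ and joins the two parts of $P\setminus\{v\}$, so it has a site $q\notin P$ with $V(q)>V(v)$. The new piece is $(1/2+Kw_j)$-open for $V$, so $q$ is interior to $Q$, as required.

\emph{Case 2: the endpoints of $Q$ lie on old pieces $O_i$ and $O_{i'}$.} If $v$ is on an old piece and lies between these endpoints on $P$ as well, we apply~\eqref{eq:opt} to $P$. This covers the case $i=i'$ and the case $v\in O_0\cup O_8$.

In the remaining cases $i\ne i'$ and $V'(v)<1/2-h$. We are then done if $Q$ contains a wall or if~\eqref{eq:hard} applies. So suppose that $Q$ has no wall and that $\{i,i'\}$ is an inner turn of $\sigma$. By (G1), $Q$ does not reach depth $2\rho$ in $R_{s'}$ or $R_{t'}$.

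If $i\in\{1,2,3\}$, then $Q$ starts in the region bounded by $O_0$, $O_4$ and the lines $x=s'+6/5$ and $x=t'-6/5$. It cannot leave this region, so it cannot reach $O_6\cup O_7\cup O_8$. Therefore $\{i,i'\}=\{4,5\}$.

Since $\{4,5\}$ is also an inner turn of $\sigma^*$, the only remaining possibility is that $v$ is interior to the new piece for this turn. Then $V'(v)\le1/2-Kw_{s'}$. On the other hand, the inner anchor of $O_4$ lies between the endpoints of $Q$ on $P$, and its label exceeds $1/2-Kw_{s'}$. Applying~\eqref{eq:opt} at this anchor proves the claim.

\smallskip
\emph{Step 4. Conclusion.} By Lemma~\ref{lem:surgery}(i), each reduced outcome has optimal path $P'$, with the labels $V'$ along it. This gives (F1). For a grid scale $j\in(s',t')$, neither the path nor the labels have changed in $R_j^+$, so~\eqref{eq:hard} for $\{1,2\}$ gives (F2). Finally, $P'\cap S_j$ consists of parts of $O_1$ and $O_2$ and of a new piece whose interior labels are at most $1/2-Kw_{s'}<1/2-c_0w_j$. There are at least $(1-4\eps)L-1$ grid scales in $(s',t')$, so (H4) gives (F3).
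\end{proof}

\begin{lemma}\label{lem:rungs}
There exists $b_0\in(0,1)$, depending only on $a$, such that for every truncation with $t'\in\CI$,
\[
\p[F(s',t')]\le e^{-b_0L}\,\p[P\in\CA\cap E_{z,\phi}(\sigma^*,s',t',\delta')]+e^{-aL}.
\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:good} afresh, with $\rho=1/1000$ and $\theta=1/4$. The resulting $K,N$ depend only on $a$. On $F=F(s',t')$, let $\mathcal J$ be the set of good scales among those in (F3). Outside an event of probability $e^{-aL}$, we have $|\mathcal J|\ge L/2$. We will show that a rung can be inserted at any $j\in\mathcal J$ without changing $P$.

By (G2), the rectangle $[j-\rho,j+\rho]\times[y_1-1/50,y_2+1/50]$ is crossed the long way by a $(1/2+Kw_j)$-open path. Let $X$ be a minimal set of sites of this crossing such that some bypass of $P$ from lane $1$ to lane $2$ has all of its interior vertices low or in $X$. By minimality, $X$ consists of window sites off $P$.

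We claim that $X\subseteq\Pi_j$. Let $v\in X$, and let $\omega$ be the union of $P$, $X$ and the low vertices in $B(v,|v-z|/100)$. This set is $(1/2+Kw_j)$-open by (G2) and (O2). The two halves of the bypass, continued along $P$, lead from $v$ to the boundary of the ball. They lie in distinct components of $\omega\setminus\{v\}$, since otherwise $v$ could be removed from $X$. Thus $v\in\Pi_j$.

Now select two kinds of window sites in $R_j$.
\begin{itemize}
\item A site of $X$ with label above $1/2-c_0w_j/2$ is assigned the interval $[1/2-c_0w_j,\,1/2-c_0w_j/2]$. We say that it is \emph{lowered}.
\item A site off $P\cup X$ with label below $1/2+Kw_j$ is assigned the top quarter of the window.
\end{itemize}
In a full outcome, each vertex of $R_j\setminus P$ is low, in $X$, or a wall. To see that $P$ is still optimal, consider a bypass.
\begin{itemize}
\item If it has no lowered site, then its height has not decreased.
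\item If it contains a wall, then its height has not decreased either, since the old labels on $X$ were at most $1/2+Kw_j$.
\item If it has a lowered site and no wall, then by (G1) it stays within $2\rho$ of the rectangle. The sites that it skips therefore lie in $S_j$, because $\{1,2\}$ is an inner turn of $\sigma^*$. Their labels are less than $1/2-c_0w_j$, and its height is at least this number.
\end{itemize}

For $J\subseteq\mathcal J$, we perform this operation at each $j\in J$ in turn. By Lemma~\ref{lem:surgery}(i), the reduced outcomes still have optimal path $P$. They have a rung at each $j\in J$, since $X\subseteq\Pi_j$ and $h<c_0w_j/2$. By (F2), they have no rung at any other grid scale.

Let $F_J$ be the event that (F1) holds and that $J$ is exactly the set of grid scales in $(s',t')$ with a rung. Lemma~\ref{lem:surgery}(ii) gives
\[
\p[F_J]\ge q^{|J|}\,\p[F,\ J\subseteq\mathcal J],\qquad q=\Big(\frac{c_0}{16K}\Big)^N .
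\]
The events $F_J$ are disjoint. Summing over $J$, we find that the probability of (F1) is at least
\[
\E\big[(1+q)^{|\mathcal J|};F\big]\ge(1+q)^{L/2}\big(\p[F]-e^{-aL}\big).
\]
Since $q$ depends only on $a$, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mst}}\label{ss:count}

Put $a=2\lambda+22$. Write $N=N_L(P,U,\delta)$ and $N^*=N_L^*(P,U,\delta',\eps)$. For $z\in U\cap\ell\Z^2$, let $N_z^*$ be the contribution to $N^*$ of the points at distance more than $2e^{t+2}$ from $z$. The set of paths
\[
\CA=\{\dist(z,P)<200\delta\ell,\ \ N_z^*\le M\}
\]
has the stability property required above.

If $z$ is counted by $N$, then $P\in E_{z,\phi}(\sigma,s,t,(\delta+\delta')/2)$ for some $\phi$ in a fixed finite set. We apply Lemmas~\ref{lem:labels}, \ref{lem:rewire} and~\ref{lem:rungs} with $(\delta+\delta')/2$ in place of $\delta$. They give
\begin{multline*}
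\p[z\text{ is counted by }N,\ N^*\le M]\\
\le CL^2\Big(e^{-aL}+e^{-b_0L}\,\p[z\text{ is counted by }N^*,\ N_z^*\le M]\Big).
\end{multline*}

We always have $N^*\le N_z^*+CL^2e^{20L}\le N_z^*+M$. The event on the right can therefore occur for at most $2M$ points $z$ at the same time. There are $O(L^2e^{(2\lambda+20)L})$ points $z$ in all. Summing over them and putting $b=b_0/3$, we obtain for large $L$ that
\[
\E[N;\,N^*\le M]\le1+CL^2e^{-b_0L}M\le e^{-2bL}M .
\]
Markov's inequality completes the proof. \qed

\subsection{Proof of Theorems~\ref{thm:square} and~\ref{thm:tri}}

By Lemma~\ref{lem:tri}, it suffices on both lattices to consider a scaling limit $Z$ of $P$. We enlarge the given coupling so that it includes the curves $\gamma^B$ of~\eqref{eq:local}. If $\kappa>4$, then no arc of $\eta$ is contained in a simple curve, and we are done.

Suppose that $\kappa\le4$. Take $\lambda$ and $g$ from Proposition~\ref{prop:sle}, and then $b$ from Proposition~\ref{prop:mst}. Since $g$ is monotone and bounded, we can find $\delta_1<\delta_2<\delta_3<\delta_4$ in $I$ with $g(\delta_1)-g(\delta_4)<b/2$. Choose $\eps$ so that $4\eps g(\delta_4)+2\eps<b/2$, and put
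\[
M_L=\ell^{-d}e^{-((1-4\eps)g(\delta_4)-\eps)L}\ge e^{21L}.
\]
Say that a simple curve $\gamma$ is \emph{balanced} in $U$ if, for all large $L\in\CL(\delta_1)$,
\begin{equation}\label{eq:balanced}
N_L(\gamma,U,\delta_2)\ge e^{-bL}M_L\quad\text{and}\quad N_L^*(\gamma,U,\delta_3,\eps)\le M_L .
\end{equation}
This depends only on the trace of $\gamma$ in an arbitrarily small neighborhood of $\overline U$.

By Proposition~\ref{prop:sle}, a chordal $\SLE_\kappa$ is almost surely balanced in each rational disk which it meets and whose closure lies in its domain. By local absolute continuity, the following then holds almost surely for every type of $\SLE_\kappa$. Each arc has an interior point such that the curve is balanced in all sufficiently small rational disks containing that point.

Next fix rational disks $U,B$ with $\overline U\subseteq B$, and fix $\delta'\in(\delta_2,\delta_3)$. Suppose that $\gamma^B$ satisfies~\eqref{eq:balanced} for a given $L$. Then so do all sufficiently close curves, with $\delta'$ in place of $\delta_3$. For large $L$, the counts for $P^B$ and $P$ are equal. Proposition~\ref{prop:mst} therefore shows that $\gamma^B$ satisfies~\eqref{eq:balanced} with probability at most $e^{-bL}$. Hence, almost surely, no $\gamma^B$ is balanced in any such $U$.

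Finally, suppose that an arc of $\eta$ lies in $Z$. Choose an interior point of this arc as above, and a disk $B$ around it as in~\eqref{eq:local}. A simple arc which is contained in a simple curve is an arc of that curve. So $\eta$ and $\gamma^B$ have the same trace near the chosen point. One is balanced there and the other is not, which is a contradiction. \qed

\appendix

\section{$\SLE$ makes both meanders with the same exponent}\label{sec:app}

In this appendix we prove Proposition~\ref{prop:sle}. We first compare the probability of a meander around a typical point of $\eta$ with the same probability in the whole plane (Lemma~\ref{lem:harnack}). We then show that this probability decays at most exponentially in $L$ (Lemmas~\ref{lem:step} and~\ref{lem:lower}), and we finish with a law of large numbers. Throughout, $\kappa\in(0,4]$ is fixed.

Write $E_z=\bigcup_\phi E_{z,\phi}$. For $t-s=10L$, let $p(L,\delta)$ be the probability that a two-sided whole-plane $\SLE_\kappa$ belongs to $E_0(\sigma,s,t,\delta)$. By scale invariance it does not depend on $s$. By invariance under $\zeta\mapsto-1/\zeta$, it is also the probability of $E_0(\sigma^*,s,t,\delta)$.

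\begin{lemma}\label{lem:harnack}
For $\delta<\delta'$ there exists $C$ such that the following holds. If $\tau\in\{\sigma,\sigma^*\}$, $t-s=10L$ and $\dist(w,\partial D)\ge Ce^t$, then
\[
\p^w[E_w(\tau,s,t,\delta)]\le Cp(L,\delta'),\qquad \p^w[E_w(\tau,s,t,\delta')]\ge C^{-1}p(L,\delta).
\]
\end{lemma}

\begin{proof}
Let $k$ be a large constant, and stop the curve when the conformal radius from $w$ equals $e^{t+k}$. It has not yet entered $B(w,e^{t+k}/4)$. Let $f$ map $\D$ conformally onto the remaining domain, taking $0$ to $w$ and $1$ to the tip. By (S3), the law of the preimage of the rest of the curve has density bounded above and below with respect to a fixed law $\nu$. Here $\nu$ is two-sided radial $\SLE_\kappa$ in $\D$ with stationary angle. For the two-sided whole-plane curve, the same construction gives exactly $\nu$.

By the distortion theorem, $f(\zeta)=w+e^{t+k+i\phi}\zeta(1+O(|\zeta|))$ for some $\phi$. On $B(0,e^{2-k})$, the map $f$ is thus a translation in logarithmic coordinates up to an error $O(e^{-k})$. So $f$ and $f^{-1}$ carry meanders to meanders while increasing $\delta$ by $O(e^{-k})$. Both bounds follow once $k$ is large.
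\end{proof}

A related lower bound for following a long path is in \cite[Appendix~A]{MQ}. We also need to rule out backtracking, so we use a one-step estimate which is uniform in the past of the curve.

\begin{lemma}\label{lem:step}
There exists $c>0$ such that the following holds. Suppose that $D$ is simply connected, $0\in\partial D$, and $D\supseteq\{re^{i\phi}:0<r<2,\ |\phi|<1/10\}$. Run an $\SLE_\kappa$ from the prime end $0$ of this sector to a target which can be joined to $1$ in $D\setminus\overline{B(0,1/2)}$. With probability at least $c$, it first exits $\D$ within distance $1/100$ of $1$, and its content up to that time is at least $c$.
\end{lemma}

\begin{proof}
Let $f\colon\h\to D$ take $0$ and $\infty$ to the endpoints of the curve, with $|f^{-1}(1)|=1$. For $r\le1/2$, let $I_r$ be the component of $D\cap\partial B(0,r)$ which contains $r$. It separates the starting point from $1$ and from the target. Let $D_r$ be the component of $D\setminus I_r$ on the side of the starting point.

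Let $0<x\le3/2$. With probability bounded below, a Brownian motion from $x$ moves along the sector to the neighborhood of $x/8$ and then goes around $0$ in a prescribed direction. So both sides of $\partial D$ have harmonic measure at least $c$ from $x$. Hence $f^{-1}((0,3/2])$ lies in a fixed cone $\{c<\arg<\pi-c\}$. The segment $[x/2,x]$ has bounded hyperbolic length, so $\mathrm{Im}f^{-1}(x)\ge cx^C$.

We next claim that there is a constant $C_1$ such that
\begin{equation}\label{eq:pocket}
f\big(\h\cap B(0,|f^{-1}(x)|)\big)\subseteq D_r\quad\text{whenever }C_1x\le r\le1/2 .
\end{equation}
Otherwise the crosscuts $f^{-1}(I_x)$ and $f^{-1}(I_r)$ would be within distance $2|f^{-1}(x)|$ of each other. Both have diameter at least $c|f^{-1}(x)|$, so their extremal distance would be bounded. But it is at least $(2\pi)^{-1}\log(r/x)$. This proves~\eqref{eq:pocket}, which also shows that $|f^{-1}|$ is bounded by a constant on $(0,3/2]$.

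Let $\eta$ be an $\SLE_\kappa$ in $\h$ and let $T$ be the first time that $\mathrm{Im}\,\eta=\theta$. By scaling, there is a constant $C_2$ such that $\eta([0,T])\subseteq B(0,C_2\theta)$ with probability at least $3/4$. By~\eqref{eq:pocket}, on this event $f(\eta([0,T]))\subseteq D_r$, where $r\to0$ as $\theta\to0$ uniformly in $D$. No component of $D_r\cap\{r<|\zeta|<1/2\}$ separates the endpoints of the curve, since the segment $(0,1]$ and the given path to the target avoid it. By (S5), for small $\theta$ there is thus an event of probability at least $1/2$ on which also $f(\eta([0,T]))\subseteq B(0,1/2)$.

Let $x_0$ be the largest $x\le3/2$ with $\mathrm{Im}f^{-1}(x)=2\theta$, so that $x_0\le C\theta^c$. On the above event, the segment from $\eta(T)$ to $f^{-1}(x_0)$ has bounded hyperbolic length. By the distortion theorem its image lies in $B(0,Cx_0)$. Fix $\theta$ so small that this ball is contained in $B(0,1/2)$.

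Continue the segment by $f^{-1}([x_0,3/2])$. The resulting path stays above $\eta([0,T])$. It lies in a compact subset of $\h$ which does not depend on $D$, and $|f'|\asymp1$ near this set. Thicken the path to a union of squares from a fixed fine grid. If $\eta$ stays in this union until it reaches the last square, then $f(\eta)$ exits $\D$ as required.

By (S6), this has positive conditional probability given $\eta([0,T])$. Only finitely many unions and last squares are possible. So there is $c_1>0$, independent of $D$, such that the conditional probability is at least $c_1$ outside an event of probability $1/4$. The required exit therefore has probability at least $c_1/4$.

Before this exit, $\eta$ traces an arc of diameter bounded below in the fixed compact set. By (S2), all such arcs have content at least a constant outside an event of probability $c_1/8$. Conformal covariance completes the proof.
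\end{proof}

\begin{lemma}\label{lem:lower}
There exists $g_0<\infty$ such that $p(L,1/200)\ge e^{-g_0L}$ for all $L\ge1$.
\end{lemma}

\begin{proof}
Let $\eta$ be an $\SLE_\kappa$ in $\D$ from $-i$ to $i$. Take $z=0$ and $\phi=0$, let $-t$ be a large constant, and put $s=t-10L$. We form a simple path from $-i$ to $i$ as follows. It runs along the imaginary axis to the circle $x=s-12$, and then counterclockwise along this circle to lane $0$. It continues outward on lane $0$, follows $\Gamma(\sigma,s,t)$, proceeds on lane $8$ to radius $1/2$, and finally goes straight to $i$. We round its corners within log-distance $10^{-4}$.

Fix $\rho$ much smaller than the radius of these rounded corners. We apply Lemma~\ref{lem:step} repeatedly in the slit domains. At a tip $\xi$, we use a disk of radius $\rho|\xi|$ and aim at the point of the path which is ten such radii ahead. As long as all steps succeed, the tips stay within log-distance $\rho$ of the path, and successive directions differ by less than $\pi/4$. The next sector therefore avoids all earlier disks, and the rest of the path gives access to the target. So the hypotheses of the lemma continue to hold.

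After $O(L)$ steps the curve has reached radius $1/2$ on lane $8$. By (S5), it then has conditional probability at least $1/2$ of never returning to $B(0,e^{t+2})$. Thus, with probability at least $e^{-CL}$, we have both $\eta\in E_0(\sigma,s,t,1/1000)$ and $\CM(B(0,e^{s-11}))\ge e^{-CL}$.

On this event, $\eta\in E_w(\sigma,s,t,1/400)$ for every $w\in B(0,e^{s-11})$. By (S1) and Lemma~\ref{lem:harnack}, the expected content of the points of this ball with that property is at most $Cp(L,1/200)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sle}]
For $\delta\in I$, define
\[
g(\delta)=\liminf_{L\to\infty}-\frac1L\log p(L,\delta)\in[0,g_0],
\]
and let $\CL(\delta)$ be a sequence along which the lower limit is attained. We will choose $\lambda\ge g_0+21$ below, depending only on $\kappa$. Fix $U$ and $\delta''\in(\delta,\delta')$. Moving the center of a meander by $O(\ell)$ changes the relevant logarithmic coordinates by $O(1/L)$, which we can absorb by increasing the tolerance.

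We begin with~\eqref{eq:upper}. Let $X^*$ be the content of the points $w$ in a slightly larger disk for which $\eta\in E_w(\sigma^*,s',t',\delta'')$ for some truncation. By (S1) and Lemma~\ref{lem:harnack},
\[
\E[X^*]\le CL^2\max_{(1-4\eps)L\le L'\le L}p(L',\delta').
\]
By Markov's inequality and the Borel-Cantelli lemma, almost surely
\[
X^*\le e^{-((1-4\eps)g(\delta')-\eps/2)L}\quad\text{for all large }L.
\]
Each point counted by $N_L^*$ has an arc of $\eta$ of diameter $\ell$ within distance $3\ell$, and all points of this arc contribute to $X^*$. These arcs have bounded overlap. Hence (S2) gives $N_L^*\le\ell^{-d-o(1)}X^*$. Since $\log\ell^{-1}=O(L)$, this proves~\eqref{eq:upper}.

We turn to~\eqref{eq:lower}. Let $X$ be the content of the points $w\in U$ with $\eta\in E_w(\sigma,s,t,\delta'')$. The point of $\ell\Z^2$ nearest to such a $w$ is counted by $N_L$, provided that it lies in $U$. By (S2), and after shrinking $U$ slightly, it is enough to show that almost surely
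\begin{equation}\label{eq:lln}
X\ge c\,p(L,\delta)\CM(U)-e^{-(g_0+1/2)L}\quad\text{for all large }L.
\end{equation}
Indeed, $\CM(U)>0$ whenever $\eta$ meets $U$, and the last term is $o(p(L,\delta))$.

Put $r=e^{t+L}$ and $\rho=\sqrt r$. Let $T_0$ be the hitting time of a compact neighborhood of $\overline U$ in $D$. Let $T_{k+1}$ be the first time after $T_k$ at which $\eta$ is at distance $\rho$ from $\eta(T_k)$, and let $\CF_k$ be generated by $\eta|_{[0,T_k]}$. Assign the index $k$ to $w\in U$ if $\eta$ first reaches $\overline{B(w,r)}$ during $[T_k,T_{k+1})$. Let $X_k$ and $\CM_k$ be the contributions of the points of index $k$ to $X$ and $\CM(U)$.

We use (S1), and apply Lemma~\ref{lem:harnack} in the slit domain at the time at which $\overline{B(w,r)}$ is reached. This gives a constant $c\in(0,1)$ such that
\begin{equation}\label{eq:sub}
\E[\Delta_k\mid\CF_k]\ge0,\qquad\text{where }\Delta_k=X_k-c\,p(L,\delta)\CM_k .
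\end{equation}

Define $\widetilde\Delta_k$ in the same way from the stopped curve $\eta|_{[0,T_{k+2}]}$. A point $w$ of index $k$ contributes equally to $\Delta_k$ and $\widetilde\Delta_k$, unless $\eta$ leaves $B(w,\rho/2)$ between its first and last visits to $\overline{B(w,r)}$. By (S1), (S4) and reversibility,
\begin{equation}\label{eq:trunc}
\E\sum_k|\Delta_k-\widetilde\Delta_k|\le C(r/\rho)^u .
\end{equation}

The variable $\widetilde\Delta_k$ is $\CF_{k+2}$-measurable, and $|\widetilde\Delta_k|\le\CM(U\cap\eta([T_k,T_{k+2}]))$. The centered variables $\widetilde\Delta_k-\E[\widetilde\Delta_k\mid\CF_k]$ with $k$ of one parity are orthogonal. Covering $U$ by $O(\rho^{-2})$ balls of radius $O(\rho)$ and using (S2), we get
\begin{equation}\label{eq:var}
\E\Big[\Big(\sum_k\big(\widetilde\Delta_k-\E[\widetilde\Delta_k\mid\CF_k]\big)\Big)^2\Big]\le2\sum_k\E[\widetilde\Delta_k^2]\le C\rho^{2d-2}.
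\end{equation}

Recall that $d>1$. By~\eqref{eq:sub}, \eqref{eq:trunc} and~\eqref{eq:var}, the negative part of
\[
\sum_k\Delta_k=X-c\,p(L,\delta)\CM(U)
\]
has expectation at most $Cr^{u'}$, where $u'=\frac12\min(u,d-1)>0$. Since $r=e^{-(\lambda-1)L}$, we can choose $\lambda$ so that $r^{u'}\le e^{-(g_0+1)L}$. Then~\eqref{eq:lln} follows from Markov's inequality and the Borel-Cantelli lemma.
\end{proof}

\end{document}
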